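\documentclass[11pt,a4paper]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\FF}{\mathbb F_3}
\newcommand{\X}{\mathcal X}
\newcommand{\C}{\mathcal C}
\newcommand{\Per}{\mathcal P}
\newcommand{\Fun}{\mathcal U}
\newcommand{\s}{\mathsf s}
\newcommand{\g}{\mathfrak g}
\newcommand{\lh}{\mathsf h}
\newcommand{\lv}{\mathsf v}
\newcommand{\la}{\mathsf a}
\newcommand{\lb}{\mathsf b}
\newcommand{\ns}[1]{{}^*\!#1}
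\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Rips}{Rips}
\DeclareMathOperator{\st}{st}

\title{A hierarchically hyperbolic group with\\ continuum many asymptotic cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a compact non-positively curved cube complex whose fundamental group is hierarchically hyperbolic and has continuum many pairwise non-homeomorphic asymptotic cones. This answers a question of Behrstock--Hagen--Sisto in the negative, even for groups. No assumption on the continuum hypothesis is needed, and under that hypothesis the number of cones is the largest possible.

The proof has two parts. To a complete square complex we associate a cubical hierarchically hyperbolic group, and we show that the topology of each of its asymptotic cones remembers how the universal cover of the square complex is tiled at sublinear distances. We then exhibit a square complex for which this tiling encodes the arithmetic of the nonstandard integers below the scaling sequence.
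\end{abstract}

\tableofcontents

\section{Introduction}

\subsection*{Asymptotic cones and change of scale}

There are two natural ways to send the scale of a metric space to infinity. One is to take the colimit of its Rips graphs $\Rips_\sigma X$. For a quasigeodesic space, this process stabilises. Tang \cite{Tang} develops it categorically, and shows that a hierarchically hyperbolic space (HHS) is the stable Rips graph of its space of consistent tuples. Up to quasi-isometry, an HHS is therefore determined by its factor spaces and the pairwise constraints between them.

The other way is to rescale. A \emph{scale} is a pair $\s=(\omega,(d_n))$, where $\omega$ is a non-principal ultrafilter on $\N$ and $(d_n)$ is a sequence of positive integers tending to infinity. The \emph{asymptotic cone} $\Cone_\s G$ of a finitely generated group $G$ is the $\omega$--limit of the spaces $(G,d/d_n)$, where $d$ is a word metric. For instance, when $d_n=\sigma_n^2$, it is the limit of the graphs $\Rips_{\sigma_n}G$ with edges of length $1/\sigma_n$. We study whether this limit is also independent of the scale.

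Gromov \cite{Gro93} asked whether a finitely generated, or finitely presented, group can have non-homeomorphic cones. Thomas--Velickovic \cite{TV00} gave a finitely generated example, and Dru\c{t}u--Sapir \cite{DS05} gave one with continuum many cones. For finitely presented groups, Olshanskii--Sapir \cite{OS07} obtained two cones and Osin--Ould Houcine \cite{OO} obtained infinitely many. In non-positive curvature, the known source of non-uniqueness is set-theoretic. Kramer--Shelah--Tent--Thomas \cite{KSTT05} showed that a uniform lattice in $\mathrm{SL}_3(\R)$ has $2^{2^{\aleph_0}}$ cones if the continuum hypothesis fails, and only one if it holds.

Behrstock--Hagen--Sisto \cite[Introduction]{HHS2} asked whether any two asymptotic cones of an HHS are bilipschitz equivalent. A tree with very sparse branching shows that some homogeneity is needed, so the substance of the question concerns hierarchically hyperbolic groups (HHGs). The evidence has been positive. Uniqueness holds for hyperbolic groups \cite{DP01} and for $3$--manifold groups \cite{Sis}. Casals-Ruiz--Hagen--Kazachkov \cite{CRHK} proved it for HHGs satisfying additional algebraic conditions, a class which contains mapping class groups and compact special groups. We show that it fails in general.

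\begin{theorem}[Cones remember the scale]\label{thm:main}
There is a compact non-positively curved cube complex of dimension $4$ whose fundamental group $G$ is an HHG with the following property. Let $\s=(\omega,(2^{2^{j_n}}))$ and $\s'=(\omega',(2^{2^{j'_n}}))$ be scales, where $j_n,j_n'\in\N$. If $\Cone_\s G$ and $\Cone_{\s'}G$ are homeomorphic, then
\[\lim_\omega\,(j_n \bmod m)=\lim_{\omega'}\,(j'_n\bmod m)\qquad\text{for every } m\geq 1.\]
\end{theorem}

\begin{corollary}[Continuum many cones]\label{cor:continuum}
The group $G$ has at least $2^{\aleph_0}$ pairwise non-homeomorphic asymptotic cones. They can be obtained from any one non-principal ultrafilter by varying the scaling sequence, or from the sequence $d_n=n$ by varying the ultrafilter.
\end{corollary}

Under the continuum hypothesis no finitely generated group has more than $2^{\aleph_0}$ cones \cite{KSTT05}, so the bound cannot be improved in ZFC. To our knowledge, $G$ is the first finitely presented group shown in ZFC to have uncountably many cones, and the first CAT(0) group shown in ZFC to have more than one. All of its cones are contractible, so they cannot be told apart by homotopy invariants.

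\subsection*{Tile matrices}

Our invariant is built from pairwise data. Let $K$ be a complete square complex in the sense of Wise \cite{Wis07} (see Definition \ref{def:csc}). Its universal cover is a product of trees $T_\lh\times T_\lv$, with edge sets $E_\lh$ and $E_\lv$. The \emph{tile matrix} of $K$ is the function $M$ on $E_\lh\times E_\lv$ which sends $(e,f)$ to the square of $K$ lying under $e\times f$.

Given a scale $\s$, consider sequences of edges whose distance from a base vertex is $o(d_n)$ along $\omega$, identified when they agree $\omega$--almost everywhere. They form sets $E_{\lh,\s}$ and $E_{\lv,\s}$. Since $K$ has finitely many squares, $M$ extends to a matrix $M_\s$ on $E_{\lh,\s}\times E_{\lv,\s}$. Two matrices are \emph{isomorphic} if there are bijections between their rows and between their columns which preserve all entries.

The part of $T_\lh\times T_\lv$ described by $M_\s$ collapses to a single point in the asymptotic cone. Nevertheless, it can be made visible by attaching tori to $K$.

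\begin{theorem}[Recovering the tile matrix]\label{thm:recover}
Every complete square complex $K$ embeds, after subdivision, in a compact non-positively curved cube complex $\widehat K$ of dimension $4$ such that $G=\pi_1\widehat K$ satisfies the following.
\begin{enumerate}
\item $G$ is a hierarchically hyperbolic group.
\item If $\Cone_\s G$ and $\Cone_{\s'}G$ are homeomorphic, then $M_\s$ is isomorphic to $M_{\s'}$ or to its transpose.
\end{enumerate}
\end{theorem}

The strategy of extracting a nonstandard structure from the topology of a cone comes from \cite{KSTT05}. The use of top-dimensional flats goes back to Kleiner--Leeb \cite{KL97}, and we apply it in a form due to Bowditch \cite{Bow18}. The flats are organised by an analogue of the extension graph of Kim--Koberda \cite{KK13}, whose short cycles are rigid in the manner of Bestvina--Kleiner--Sageev \cite{BKS08}.

\subsection*{Arithmetic below the scale}

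It remains to find a square complex for which $M_\s$ depends on $\s$. Let $\Z_\s$ be the group of nonstandard integers which are $o(d_n)$. There is a largest nonstandard integer $N_\s$ such that $2^{2^{N_\s}}\in\Z_\s$ (see Section \ref{sec:ultra}).

\begin{theorem}[An arithmetic square complex]\label{thm:arith}
There is a complete square complex with the following property. If $M_\s$ is isomorphic to $M_{\s'}$ or to its transpose, then $\Z_\s\cong\Z_{\s'}$ as ordered groups, and $N_\s$ and $N_{\s'}$ have the same residue modulo every standard integer $m\geq1$.
\end{theorem}

The complex is explicit. It consists of three coupled copies of a linear recurrence over $\FF$. A single copy is a relative of the square complexes associated with bireversible automata \cite{GM05}, in particular those generating lamplighter groups \cite{BDR16}.

\subsection*{Organisation}

Section \ref{sec:background} recalls what we need about cube complexes, ultrapowers and median spaces. Theorem \ref{thm:arith} is proved in Section \ref{sec:arith}. In Section \ref{sec:decorate} we construct $\widehat K$, show that its fundamental group is an HHG, and study its flats. Section \ref{sec:cones} passes to asymptotic cones and completes the proofs of Theorems \ref{thm:recover} and \ref{thm:main}.

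\section{Cube complexes and asymptotic cones}\label{sec:background}

\subsection{Gates and factor systems}

We give the vertex set of a CAT(0) cube complex its combinatorial metric. A hyperplane \emph{crosses} a subcomplex if it is dual to an edge of that subcomplex. Two convex subcomplexes are \emph{parallel} if they are crossed by the same hyperplanes. The closest-point projection to a convex subcomplex $Y$ is the \emph{gate map} $\g_Y$, and it is $1$--Lipschitz. The following facts are standard; see \cite[Section 2]{HHS1} for background.

\begin{lemma}[Gates]\label{lem:gates}
Let $Y$ and $Y'$ be convex subcomplexes.
\begin{enumerate}
\item The subcomplex $\g_Y(Y')$ is convex. It is crossed by exactly those hyperplanes which cross both $Y$ and $Y'$.
\item For a vertex $x\in\g_Y(Y')$, the hyperplanes separating $x$ from $\g_{Y'}(x)$ are those separating $Y$ from $Y'$. Each of them crosses every hyperplane which crosses both $Y$ and $Y'$.
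\item If $Y\cap Y'\neq\emptyset$, then $\g_Y(Y')=Y\cap Y'$, and $d(x,Y\cap Y')\leq d(x,Y)+d(x,Y')$ for every vertex $x$.
\item An edge which meets $Y$, and whose hyperplane crosses $Y$, lies in $Y$. \qed
\end{enumerate}
\end{lemma}

We also use the Helly property: finitely many pairwise intersecting convex subcomplexes have a common vertex. Similarly, finitely many pairwise crossing hyperplanes cross a common cube.

A \emph{factor system} \cite[Definition 8.1]{HHS1} in a CAT(0) cube complex $\X$ is a family $\mathfrak F$ of non-empty convex subcomplexes with these properties:
\begin{itemize}
\item $\mathfrak F$ contains $\X$ and every non-trivial convex subcomplex parallel to a combinatorial hyperplane;
\item each vertex lies in a uniformly bounded number of members of $\mathfrak F$;
\item if $Y,Y'\in\mathfrak F$, then $\g_Y(Y')$ belongs to $\mathfrak F$ or has uniformly bounded diameter.
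\end{itemize}

\begin{theorem}[Factor systems {\cite[Section 8 and Remark 13.2]{HHS1}}]\label{thm:factor}
A group acting properly and cocompactly on a CAT(0) cube complex, and preserving a factor system, is an HHG. \qed
\end{theorem}

\subsection{Ultrapowers}\label{sec:ultra}

Fix a scale $\s=(\omega,(d_n))$. Write $\ns A=A^\N/\omega$ for the ultrapower of a set $A$. Functions and relations on $A$ extend to $\ns A$ coordinatewise. A subset of $\ns A$, or a function on $\ns A$, is \emph{internal} if it is given by a sequence of subsets of $A$, or of functions on $A$. Every non-empty internal subset of $\ns\N$ has a least element; we refer to this as \emph{internal induction}. Set
\[\Z_\s=\{(a_n)\in\ns\Z : \lim_\omega a_n/d_n=0\}.\]
This is a convex subgroup of $\ns\Z$ containing $\Z$. For a graph $T$ with base vertex $o$, let $T_\s$ be the set of vertices $x$ of $\ns T$ with $d(o,x)\in\Z_\s$.

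Let $J\in\ns\N$ be maximal subject to $2^{2^J}\leq (d_n)$. Then $2^{2^{J-1}}\leq(\sqrt{d_n})$ lies in $\Z_\s$, whereas $2^{2^{J+1}}$ does not. Hence $N_\s$ exists, and equals $J-1$ or $J$. If $d_n=2^{2^{j_n}}$, then $N_\s=(j_n-1)$.

\subsection{Top-dimensional flats in median spaces}

An asymptotic cone of a finite-dimensional CAT(0) cube complex is a complete geodesic median metric space. Its median is the limit of the cubical medians, and its rank is at most the dimension of the complex \cite{Bow13}. By a \emph{$k$--box} we mean a subalgebra isomorphic to $[0,1]^k$ as a topological median algebra.

\begin{theorem}[Bowditch {\cite[Proposition 4.3]{Bow18}}]\label{thm:bowditch}
Let $\C$ be a complete connected median metric space of rank at most $r$. Every closed subset of $\C$ homeomorphic to $\R^r$ is a locally finite union of boxes. \qed
\end{theorem}

\section{Tile matrices and arithmetic}\label{sec:arith}

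\begin{definition}[Complete square complex]\label{def:csc}
A \emph{complete square complex} is a finite connected square complex whose edges are directed, and are declared horizontal or vertical, subject to the following conditions.
\begin{itemize}
\item Each square is a copy of $[0,1]^2$, attached by a map which respects both the directions of its sides and their division into horizontal and vertical.
\item The link of each vertex is the complete bipartite graph on the horizontal and vertical edge-ends at that vertex.
\item Each vertex has an outgoing horizontal edge and an outgoing vertical edge.
\end{itemize}
\end{definition}

The universal cover of such a complex is a product $T_\lh\times T_\lv$ of infinite directed trees \cite{Wis07}. We write $e^-$ and $e^+$ for the initial and terminal vertices of an edge $e$.

\subsection{A linear square complex}

Let $K_0$ have vertex set $\FF$, with one horizontal and one vertical edge for every ordered pair of vertices, loops included. Attach a square with corners $c_{00},c_{10},c_{01},c_{11}$ whenever
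\begin{equation}\label{eq:rule}
c_{11}=c_{00}+c_{10}+c_{01}.
\end{equation}
Any three corners determine the fourth, so $K_0$ is a complete square complex.

We describe its universal cover explicitly. Let $t$ be the shift on functions $u\colon\Z\to\FF$, given by $(tu)(j)=u(j+1)$. Make these functions the vertices of a directed graph by declaring
\[u\to u'\quad\Longleftrightarrow\quad (t-1)u'=(t+1)u.\]
Equivalently, $u'(j+1)=u(j)+u'(j)+u(j+1)$ for all $j$. Each function has three out-neighbours, and at any given $j$ they take three distinct values. The same holds for in-neighbours. There is a loop at the zero function.

Let $T$ be the universal cover of the component of the zero function, with base vertex $o$ above $0$. A vertex $x\in T$ determines a function $u_x$. It also has a \emph{height} $h(x)\in\Z$, which vanishes at $o$ and increases by one along each directed edge. Define
\begin{equation}\label{eq:R}
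R(x,y)=u_x(h(y))+u_y(h(x)).
\end{equation}

\begin{lemma}[Universal cover]\label{lem:cover}
The function $R$ is the vertex map of a covering $T\times T\to K_0$.
\end{lemma}

\begin{proof}
If $x\to x'$ and $y\to y'$, then each of the two summands in \eqref{eq:R} satisfies \eqref{eq:rule} on the corresponding square. So $R$ extends to a map of square complexes. For fixed $y$, the value $R(x',y)$ runs once through $\FF$ as $x'$ runs through the out-neighbours of $x$, and likewise for the in-neighbours. The same holds with the factors exchanged. The map is therefore an isomorphism on vertex links.
\end{proof}

\begin{lemma}[Periodic functions]\label{lem:periods}
Let $q$ be a power of $3$.
\begin{enumerate}
\item If $d(o,x)\leq q$, then $u_x$ has period $2q$.
\item If $u$ has period $2q$ and $a\in\Z$, then there is $x\in T$ with $u_x=u$, $h(x)=a$ and $d(o,x)\leq4q+|a|$.
\end{enumerate}
\end{lemma}

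\begin{proof}
In characteristic $3$ we have $(t^2-1)^q=t^{2q}-1$. If $(t^2-1)^k$ annihilates a function, then $(t^2-1)^{k+1}$ annihilates all of its neighbours. This proves (1).

For (2), write $u=u^++u^-$ with $(t-1)^qu^+=0$ and $(t+1)^qu^-=0$. On $\ker(t-1)^q$, the operator $A=(t-1)(t+1)^{-1}$ satisfies $A^q=0$ and $Av\to v$ for all $v$. So $u^+$ reaches $0$ in $q$ backward steps. In the same way, using $(t+1)(t-1)^{-1}$, the function $u^-$ reaches $0$ in $q$ forward steps.

Consider walks consisting of $q$ backward steps, then $2q$ forward steps, then $q$ backward steps. There is such a walk from $u^+$ to $0$: go to $0$ and remain on the loop. There is also one from $u^-$ to $0$: take any $q$ backward steps, retrace them, go forward to $0$, and remain there. The edge relation is linear, so the sum of these walks is a walk from $u$ to $0$. It has as many forward steps as backward steps. Reverse it, precede it by $|a|$ steps around the loop in the appropriate direction, and lift the result to $T$.
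\end{proof}

Let $\Fun_\s$ be the set of internal functions $\ns\Z\to\FF$ which have a period of the form $2\cdot3^k\in\Z_\s$, where $k\in\ns\N$. It is a vector space over $\FF$. Lemma \ref{lem:periods} shows that
\begin{equation}\label{eq:onto}
\{(u_x,h(x)) : x\in T_\s\}=\Fun_\s\times\Z_\s.
\end{equation}
Let $\Per_\s$ be the family of sets $\{a\in\Z_\s: u(a)=0\}$ with $u\in\Fun_\s$. It is invariant under translation. Both the height and $\Per_\s$ can be read off from $R$.

\begin{lemma}[Reading heights]\label{lem:heights}
\leavevmode
\begin{enumerate}
\item Vertices $x,x'\in T_\s$ have the same height if and only if there is $x''\in T_\s$ such that $R(x,y)+R(x',y)+R(x'',y)=0$ for all $y\in T_\s$.
\item The sets $\{x\in T_\s:R(x,y)=R(x,y')\}$, where $y,y'\in T_\s$ have the same height, are exactly the sets $\{x\in T_\s: h(x)\in Z\}$ with $Z\in\Per_\s$.
\end{enumerate}
\end{lemma}

\begin{proof}
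If $h(x)=h(x')$, use \eqref{eq:onto} to choose $x''$ of the same height with $u_{x''}=-u_x-u_{x'}$. Conversely, suppose that $x''$ exists. Given $v\in\Fun_\s$, apply the identity to two vertices $y$ of height $0$, one with $u_y=v$ and one with $u_y=0$. Subtracting gives
\[v(h(x))+v(h(x'))+v(h(x''))=0.\]
If the three heights are not all equal, then one of them occurs exactly once. Take $v$ to be the indicator function of its residue class modulo $2\cdot3^k$, where $3^k\in\Z_\s$ exceeds the differences between the heights. The sum is then $1$, a contradiction.

If $h(y)=h(y')$, then $R(x,y)-R(x,y')=(u_y-u_{y'})(h(x))$. So (2) follows from \eqref{eq:onto}.
\end{proof}

\subsection{Encoding addition}

We now define the complex $K$ of Theorem \ref{thm:arith}. Its horizontal edges and squares come in two \emph{types} $\varepsilon\in\{1,2\}$. Call a coordinate $i\in\{1,2,3\}$ \emph{active} for type $\varepsilon$ if $i=\varepsilon$ or $i=3$.
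\begin{itemize}
\item The vertex set is $\FF^3$, and there is a vertical edge for every ordered pair of vertices.
\item There is a horizontal edge of type $\varepsilon$ for every ordered pair of vertices which agree in the inactive coordinate.
\item There is a square of type $\varepsilon$ for every quadruple $(c_{00},c_{10},c_{01},c_{11})$ of vertices which satisfies \eqref{eq:rule} in both active coordinates, and satisfies $c_{00}=c_{10}$ and $c_{01}=c_{11}$ in the inactive one. Its horizontal sides $(c_{00},c_{10})$ and $(c_{01},c_{11})$ have type $\varepsilon$.
\end{itemize}
A horizontal and a vertical edge-end at a vertex specify a type and three corners, and these determine the fourth corner. So $K$ is a complete square complex. Choose the base vertex of $T_\lh\times T_\lv$ above $0$.

The $i$--th coordinate defines a map $K\to K_0$, which collapses the horizontal edges for which $i$ is inactive. Its based lift respects the two factors, so it has the form
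\[\tau_i\times\tau_i'\colon T_\lh\times T_\lv\to T\times T.\]
The maps $\tau_i$ and $\tau_i'$ are $1$--Lipschitz, and edge paths in $T$ lift along them to paths of the same length. Hence $e\mapsto\tau_i(e^-)$ maps $E_{\lh,\s}$ onto $T_\s$, and $f\mapsto\tau'_i(f^-)$ maps $E_{\lv,\s}$ onto $T_\s$. By Lemma \ref{lem:cover}, the entry $M(e,f)$ determines all the values $R(\tau_i(e^\pm),\tau'_i(f^\pm))$. It also determines the type of $e$.

\begin{proposition}[Additive structure]\label{prop:additive}
The matrix $M_\s$ is never isomorphic to the transpose of $M_{\s'}$. If it is isomorphic to $M_{\s'}$, then there is a group isomorphism $\theta\colon\Z_\s\to\Z_{\s'}$ with $\theta(1)=1$ which carries $\Per_\s$ onto $\Per_{\s'}$.
\end{proposition}

\begin{proof}
The type of $M(e,f)$ is independent of $f$ but not of $e$. This proves the first assertion.

Let $\alpha\colon E_{\lh,\s}\to E_{\lh,\s'}$ and $\beta\colon E_{\lv,\s}\to E_{\lv,\s'}$ be bijections which preserve entries. Put $h_i(e)=h(\tau_i(e^-))$. For $i=1,2$, this is the signed number of edges of type $i$ between the base vertex and $e^-$. Thus $(h_1,h_2)$ maps $E_{\lh,\s}$ onto $\Z_\s^2$, and $h_3=h_1+h_2$.

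By Lemma \ref{lem:heights}(1), the relation $h_i(e)=h_i(e')$ can be expressed in terms of the matrix. So $\alpha$ induces bijections $\theta_i\colon\Z_\s\to\Z_{\s'}$ with $h_i\circ\alpha=\theta_i\circ h_i$. They satisfy
\[\theta_3(a+b)=\theta_1(a)+\theta_2(b)\qquad\text{for all } a,b\in\Z_\s.\]
Setting $a=0$ or $b=0$ shows that $\theta=\theta_i-\theta_i(0)$ does not depend on $i$. It follows that $\theta$ is additive.

Choose an edge $e$ of type $1$, and an edge $e'$ starting at $e^+$. Then $h_1(e')=h_1(e)+1$. The functions $R(\tau_1(e^+),\cdot)$ and $R(\tau_1(e'^-),\cdot)$ agree on $T_\s$, and this condition is expressed by the matrix. So the corresponding functions for $\alpha e$ and $\alpha e'$ agree on $T_{\s'}$. Lemma \ref{lem:heights}(1), with $x''=x$, shows that $\tau_1((\alpha e)^+)$ and $\tau_1((\alpha e')^-)$ have the same height. Since $\alpha e$ has type $1$, we get $h_1(\alpha e')=h_1(\alpha e)+1$. Hence $\theta(1)=1$.

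As $R$ is symmetric, Lemma \ref{lem:heights}(1) also shows that $\beta$ and its inverse preserve equality of the heights $h(\tau_1'(f^-))$. By Lemma \ref{lem:heights}(2), the map $\theta_1$ carries $\Per_\s$ onto $\Per_{\s'}$. So does its translate $\theta$.
\end{proof}

\subsection{Order and squaring}

The last step of the next proof is a classical device for defining squares from divisibility; compare \cite{Rob49}.

\begin{lemma}[Arithmetic structure]\label{lem:order}
Let $\theta$ be as in Proposition \ref{prop:additive}. Then $\theta$ and $\theta^{-1}$ preserve the order, the internal subsets of intervals $[0,b]$, and the relation $b=a^2$ between positive elements.
\end{lemma}

\begin{proof}
The subgroups of $\Z_\s$ belonging to $\Per_\s$ are the groups $H_q=q\,\ns\Z\cap\Z_\s$, where $q>0$ divides some $2\cdot3^k\in\Z_\s$. They are directed under reverse inclusion. Given $a\neq0$, all sufficiently small ones have $q>2|a|$. For such $q$, we claim that $a>0$ if and only if there is $Z\in\Per_\s$ such that
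\[0\in Z,\qquad -a\notin Z,\qquad z+1\in Z\ \text{ for all } z\in Z\setminus(a+H_q).\]
If $a>0$, take $Z=[0,a]+H_q$. If $a<0$, then $[0,-a)$ is disjoint from $a+H_q$, so the first and third conditions force $-a\in Z$ by internal induction. Positivity is thus characterised using only $+$, $1$ and $\Per_\s$.For $0\leq b\in\Z_\s$, the internal subsets of $[0,b]$ are exactly the sets $Z\cap[0,b]$ with $Z\in\Per_\s$, since we may use a period larger than $b$. So they are preserved.

For positive $a$ and $b$, we have $a\mid b$ if and only if there is an internal set $Z\subseteq[0,b]$ which contains $b$, and contains $z-a$ for each non-zero $z\in Z$. So divisibility is preserved. Finally, $b=a^2$ if and only if $a+b$ is the least positive common multiple of $a$ and $a+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:arith}]
Proposition \ref{prop:additive} and Lemma \ref{lem:order} give an isomorphism $\theta\colon\Z_\s\to\Z_{\s'}$ of ordered groups. Consider
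\[\Sigma_\s=\{2^{2^j}:0\leq j\leq N_\s\}.\]
By internal induction, this is the unique internal subset of an interval $[0,b]\subseteq\Z_\s$ with the following properties: its least element is $2$; each other element is the square of the preceding one; and the square of its greatest element does not lie in $\Z_\s$. Lemma \ref{lem:order} therefore gives $\theta(\Sigma_\s)=\Sigma_{\s'}$.

Fix a standard $m\geq1$, and partition $\Sigma_\s$ into $m$ internal sets according to the residue of $j$. Their images form an internal partition of $\Sigma_{\s'}$, indexed by $\Z/m\Z$. The least element has index $0$, and passing to the next element adds $1$ to the index. By internal induction, this is again the partition by residues. Since $\theta$ maps the greatest element to the greatest element, $N_\s$ and $N_{\s'}$ have the same residue.
\end{proof}

\section{Decorated square complexes}\label{sec:decorate}

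From now on $K$ is an arbitrary complete square complex. Number its squares $1,\dots,\kappa$, so that $M$ takes integer values, and put $L=2\kappa+2$.

\subsection{The construction}

Let $\Delta$ be the following finite graph. Begin with a path on four vertices $\la,\lv,\lh,\lb$, in this order. For each square $c$ of $K$, add a new path $P_c$ of length $L+c$ from $\la$ to $\lb$. The graph $\Delta$ has no cycles of length less than $5$. Its vertices other than $\lh$ and $\lv$ are called \emph{blocks}.

Let $K'$ be the cubical subdivision of $K$. We assign to each block $B$ a subcomplex $Y_B\subseteq K'$. For $B=\la$, it is the union of the vertical midlines of all squares of $K$. For $B=\lb$, it is the union of the horizontal midlines. If $B$ is an interior vertex of $P_c$, it is the centre of the square $c$.

\begin{definition}[Decorated complex]
For each block $B$, let $\mathbb T_B$ be a $2$--torus with one vertex $*$, two edges and one square. Define $\widehat K$ to be the subcomplex of $K'\times\prod_B\mathbb T_B$ consisting of the points $(x,(z_B))$ such that the blocks $B$ with $z_B\neq*$ are pairwise adjacent in $\Delta$ and satisfy $x\in Y_B$.
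\end{definition}

Give the horizontal and vertical edges of $K'$ the \emph{labels} $\lh$ and $\lv$. Give the edges in the two directions of $\mathbb T_B$ the labels $B^1$ and $B^2$. Every label then lies over a vertex of $\Delta$. We say that two labels \emph{commute} if they are distinct and lie over equal or adjacent vertices.

\begin{lemma}[Corners]\label{lem:corners}
A collection of edge-ends at a vertex of $\widehat K$ is the corner of a cube if and only if their labels pairwise commute. In that case the corner is unique.
\end{lemma}

\begin{proof}
An edge of $Y_B$ is vertical if $B=\la$ and horizontal if $B=\lb$, and no other $Y_B$ contains an edge. So the labels of a cube commute. Conversely, pairwise commuting labels lie over a vertex or an edge of $\Delta$. For the edge $\lv\lh$, we use that $K'$ has complete bipartite links. For the edge $\la\lv$, we use that every vertical edge of $K'$ meeting $Y_\la$ lies in $Y_\la$. The edge $\lh\lb$ is similar. The remaining cases are immediate from the definition.
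\end{proof}

All links are therefore flag complexes, and $\widehat K$ is non-positively curved. It has dimension $4$, and the labels of any $4$--cube are the four labels over two adjacent blocks. Let $\X$ be its universal cover and let $G=\pi_1\widehat K$. Opposite sides of a square have the same label, so hyperplanes of $\X$ have labels, and crossing hyperplanes have commuting labels.

We shall repeatedly use the following consequence of Lemma \ref{lem:corners}. Suppose that the label of an edge at $x$ commutes with every label on a path from $x$ to $y$. Then we can \emph{transport} the edge along the path, one square at a time, to an edge at $y$ dual to the same hyperplane.

\subsection{Hierarchical hyperbolicity}

Given a set $U$ of labels, consider the union of the cubes of $\X$ all of whose labels lie in $U$. Let $\X(x,U)$ be its component containing the vertex $x$. This subcomplex is locally convex, and hence convex. For a set $W$ of labels, let $W^\perp$ be the set of labels commuting with every member of $W$.

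\begin{lemma}[Gate formula]\label{lem:formula}
Let $Y=\X(y,U)$ and $Y'=\X(y',U')$, and let $W$ be the set of labels of the hyperplanes separating them. For every vertex $x\in\g_Y(Y')$ we have
\[\g_Y(Y')=\X(x,U\cap U'\cap W^\perp).\]
\end{lemma}

\begin{proof}
The inclusion $\subseteq$ follows from Lemma \ref{lem:gates}(1) and (2). Conversely, take an edge with label in $U\cap U'\cap W^\perp$ at a vertex $z$ of $\g_Y(Y')$. It lies in $Y$. Transport it along a geodesic from $z$ to $\g_{Y'}(z)$. The resulting edge lies in $Y'$, so the dual hyperplane crosses both $Y$ and $Y'$. By Lemma \ref{lem:gates}(1) and (4), the original edge lies in $\g_Y(Y')$.
\end{proof}

\begin{proposition}[Factor system]\label{prop:hhg}
The subcomplexes $\X(x,U)$ form a $G$--invariant factor system. In particular, $G$ is an HHG.
\end{proposition}

\begin{proof}
The family contains $\X$. Each vertex lies in boundedly many members, as there are finitely many labels. The family is closed under gates by Lemma \ref{lem:formula}. By Lemma \ref{lem:corners}, a combinatorial hyperplane with label $w$ has the form $\X(x,\{w\}^\perp)$.

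It remains to check closure under parallelism. Let $Y'$ be parallel to $Y=\X(x,U)$, where we may assume that every label in $U$ occurs in $Y$. Then $\g_{Y'}(Y)=Y'$, and the labels of hyperplanes separating $Y$ from $Y'$ commute with all of $U$. An edge with label in $U$ at a vertex $y\in Y'$ can therefore be transported into $Y$. Its hyperplane crosses $Y$, and hence $Y'$, so the edge lies in $Y'$. Thus $Y'=\X(y,U)$. Now apply Theorem \ref{thm:factor}.
\end{proof}

\subsection{The graph of flats}

A block $B$ is \emph{present} at a vertex of $\X$ if that vertex lies over $Y_B$. Write $\st B$ for the set of labels over $B$ and over its neighbours in $\Delta$. We single out four kinds of subcomplex $\X(x,U)$.
\begin{itemize}
\item A \emph{sheet} has $U=\{\lh,\lv\}$.
\item A \emph{$B$--plane} has $U=\{B^1,B^2\}$, where $B$ is present at $x$. It is a copy of $\R^2$.
\item A \emph{standard flat} has as $U$ the labels over two adjacent blocks, both present at $x$. It is a copy of $\R^4$.
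\item A \emph{$B$--region} has $U=\st B$, where $B$ is present at $x$. The block $B$ is then present at every vertex of the region. We regard $B$ as part of the data.
\end{itemize}
The carrier of a hyperplane labelled $B^1$ or $B^2$ lies in a unique $B$--region $u$. We call such a hyperplane a \emph{block hyperplane}, or more precisely a \emph{$u$--hyperplane}.

\begin{definition}[Graph of flats]
The graph $\Omega$ has the regions as vertices and the standard flats as edges. A standard flat with blocks $B$ and $B'$ joins the $B$--region and the $B'$--region which contain it.
\end{definition}

\begin{lemma}[Crossings]\label{lem:cross}
\leavevmode
\begin{enumerate}
\item A $u$--hyperplane crosses a standard flat $F$ if and only if $u$ is an endpoint of $F$.
\item If a $u$--hyperplane crosses a region $u'$, then $u$ and $u'$ are equal or adjacent in $\Omega$.
\item Distinct standard flats $F,F'$ have at most one common endpoint. The gate $\g_F(F')$ is a $B$--plane if a $B$--region is a common endpoint, and is a vertex if there is no common endpoint.
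\end{enumerate}
\end{lemma}

\begin{proof}
Let $u$ be a $B$--region. If a $u$--hyperplane crosses $F$, then $B$ is one of the blocks of $F$, and $F\subseteq u$. For the converse, consider the lines labelled $B^1$ through the vertices of $u$. Every other label in $\st B$ commutes with $B^1$, so the lines through adjacent vertices are equal or parallel. Hence all these lines are parallel, and the same holds for $B^2$. Every $u$--hyperplane therefore crosses every $B$--plane in $u$. This proves (1).

Suppose that a $u$--hyperplane is dual to an edge of a $B'$--region $u'$. If $B=B'$, then $u=u'$. Otherwise $B$ and $B'$ are adjacent, and both are present at the ends of that edge. The standard flat which they span there joins $u$ to $u'$. This proves (2).

If $F\neq F'$ had the same endpoints, they would be parallel by (1), and so disjoint. A hyperplane separating them would cross four pairwise crossing hyperplanes of $F$, which is impossible in dimension $4$. The rest of (3) follows from (1) and Lemma \ref{lem:gates}(1).
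\end{proof}

Cycles in graphs will always be embedded.

\begin{lemma}[Girth]\label{lem:girth}
The graph $\Omega$ has no cycles of length less than $5$.
\end{lemma}

\begin{proof}
It has no loops or triangles, since recording blocks gives a graph morphism to $\Delta$. It has no multiple edges by Lemma \ref{lem:cross}(3).

Suppose that $u_1,u_2,u_3,u_4$ is a cycle, where $u_i$ is a $B_i$--region. Since $\la$ and $\lb$ are not adjacent, we may assume that $B_1$ is an interior vertex of some $P_c$. Let $B'$ and $B''$ be its two neighbours. By Lemma \ref{lem:formula},
\[\g_{u_1}(u_3)=\X(x,U),\qquad U=\st B_1\cap\st B_3\cap W^\perp,\]
where $W$ is the set of labels of hyperplanes separating $u_1$ from $u_3$. By Lemma \ref{lem:cross}(1), this gate is crossed by $u_2$--hyperplanes and by $u_4$--hyperplanes.

If $U$ contained no label over $B''$, then the gate would lie in a standard flat with blocks $B_1$ and $B'$. That flat would have three endpoints $u_1,u_2,u_4$, which is absurd. So $U$ contains a label over $B''$, and likewise one over $B'$. The only vertex of $\Delta$ equal or adjacent to both $B'$ and $B''$ is $B_1$. Hence $B_3=B_1$, and all labels in $W$ lie over $B_1$. A shortest path from $u_1$ to $u_3$ then stays in $u_1$, so $u_1=u_3$. This is a contradiction.
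\end{proof}

\subsection{Short cycles and sheets}

Let $\Gamma$ be the graph obtained from the complete bipartite graph on $E_\lh$ and $E_\lv$ by replacing the edge from $e$ to $f$ with a path of length $L+M(e,f)$. We call this path the \emph{strand} over $e\times f$, and we identify it with $P_{M(e,f)}$ so that $e$ corresponds to $\la$.

Call a cycle \emph{short} if its length is less than $6L$. Since $4L+4\kappa<6L$, the short cycles of $\Gamma$ are exactly those made of four strands. The girth of $\Gamma$ is at least $4L$.

Let $X$ be the universal cover of $K'$, that is, the subdivision of $T_\lh\times T_\lv$. The projection $\widehat K\to K'$ lifts to a $1$--Lipschitz map $p\colon\X\to X$, which restricts to an isomorphism on every sheet. It sends a standard flat to the centre of a square $e\times f$, and the two blocks of the flat specify an edge of the strand over $e\times f$. It sends an $\la$--region into the hyperplane dual to an edge $e\in E_\lh$, a $\lb$--region into the hyperplane dual to an edge $f\in E_\lv$, and any other region to the centre of a square. In this way we obtain a graph morphism $\Omega\to\Gamma$.

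For a sheet $S$, let $\Omega_S\subseteq\Omega$ be the subgraph formed by the standard flats which meet $S$. There is exactly one such flat above each edge of $\Gamma$. Suppose that two edges of $\Gamma$ share a vertex. Then the corresponding flats meet $S$ at the same point, or at points joined by a vertical path in an $\la$--region, or at points joined by a horizontal path in a $\lb$--region. In each case they share the corresponding endpoint. Hence $\Omega_S\to\Gamma$ is an isomorphism.

The next result allows us to recognise these copies of $\Gamma$ inside $\Omega$.

\begin{proposition}[Rigidity of short cycles]\label{prop:short}
Every short cycle of $\Omega$ lies in $\Omega_S$ for some sheet $S$. Two edges of $\Omega$ with no common endpoint lie together in $\Omega_S$ for at most one sheet $S$.
\end{proposition}

\begin{proof}
Call a convex subcomplex \emph{saturated} if it contains the sheet through each of its vertices. If a saturated subcomplex $Y$ is disjoint from a convex subcomplex $Y'$, then a block hyperplane separates them. Indeed, the first edge of a shortest path from $Y$ to $Y'$ cannot be labelled $\lh$ or $\lv$.

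In particular, two distinct sheets are separated by a $u$--hyperplane for some region $u$. By Lemma \ref{lem:cross}(1), every standard flat meeting both sheets has $u$ as an endpoint. This proves the second assertion.

Let $\gamma$ be the girth of $\Omega$, and let $C$ be a cycle whose length satisfies $|C|+4<2\gamma$. We show in two steps that $C$ lies in some $\Omega_S$.

\emph{Step 1: no block hyperplane separates two edges of $C$.} Suppose that a $u$--hyperplane $w$ separates edges $F$ and $F'$ of $C$. Deleting these two edges leaves two disjoint arcs of $C$. The union of the regions along either arc is connected and contains $F\cup F'$, so $w$ crosses one of those regions. By Lemma \ref{lem:cross}(2), there are vertices $u_1$ and $u_2$, one on each arc, which are equal or adjacent to $u$.

Join $u_1$ to $u_2$ by a path $Q$ of length at most $2$, each of whose edges has $u$ as an endpoint. These edges are crossed by $w$, so they differ from $F$ and $F'$. The vertices $u_1,u_2$ divide $C$ into two paths. Closing them up with $Q$ gives two closed walks, of total length at most $|C|+4$. One traverses $F$ exactly once and the other traverses $F'$ exactly once, so each contains a cycle. Thus $|C|+4\geq2\gamma$, a contradiction.

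\emph{Step 2: some sheet meets every edge of $C$.} For an edge $F$ of $C$, let $F^+$ be the convex subcomplex spanned by the vertices which no block hyperplane separates from $F$. It is saturated, since block hyperplanes do not cross sheets. By the first paragraph, every sheet contained in $F^+$ meets $F$. By the same paragraph and Step 1, the subcomplexes $F^+$ pairwise intersect. They therefore have a common vertex, and the sheet through that vertex is as required.

By Lemma \ref{lem:girth} we have $\gamma+4<2\gamma$. So a shortest cycle lies in a copy of $\Gamma$, which gives $\gamma\geq4L$. Every short cycle now satisfies $|C|+4<6L+4\leq2\gamma$, and the first assertion follows.
\end{proof}

\section{Recovering the tile matrix from a cone}\label{sec:cones}

Fix a scale $\s$ and a base vertex $o\in\X$. Let $\C$ be the corresponding asymptotic cone of $\X$, and write $o$ also for its base point. This is a complete geodesic median space of rank at most $4$. As $G$ acts properly and cocompactly on $\X$, the cone $\C$ is homogeneous and homeomorphic to $\Cone_\s G$.

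\subsection{Recognising flats}

An edge $F=(F_n)$ of $\ns\Omega$ with $\lim_\omega d(o,F_n)/d_n<\infty$ has a limit $F_\infty\subseteq\C$, which we call a \emph{limit flat}. It is closed, median-convex, and homeomorphic to $\R^4$.

\begin{lemma}[Intersections]\label{lem:intersect}
Let $F\neq F'$ be edges of $\ns\Omega$ whose limits exist and intersect. Then $F_\infty\cap F'_\infty$ is homeomorphic to $\R^2$ if $F$ and $F'$ have a common endpoint, and is a point otherwise. In particular, $F_\infty$ determines $F$.
\end{lemma}

\begin{proof}
Represent a point of the intersection by vertices $x_n\in F_n$, and also by vertices $x'_n\in F'_n$. Then $\g_{F_n}(x'_n)$ lies within $d(x_n,x'_n)=o(d_n)$ of $x_n$. So the intersection lies in the limit of the gates $\g_{F_n}(F'_n)$. Conversely, every vertex of the gate lies at distance $d(F_n,F'_n)=o(d_n)$ from $F'_n$. The intersection thus equals the limit of the gates, and Lemma \ref{lem:cross}(3) applies.
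\end{proof}

\begin{lemma}[Boxes]\label{lem:boxes}
Every $4$--box in $\C$ lies in a limit flat.
\end{lemma}

\begin{proof}
Represent the sixteen corners by sequences of vertices $x^a_n$, where $a\in\{0,1\}^4$. For each $n$, a hyperplane which separates two of these vertices induces a non-trivial partition of $\{0,1\}^4$. Let $W_{n,i}$ be the set of hyperplanes inducing the partition by the $i$--th coordinate. Call the hyperplanes inducing any other non-trivial partition \emph{exceptional}.

In an exceptional partition, one side is not median-convex. So there are $a,b$ on that side, and $c$ on the other side, with $c$ between $a$ and $b$. The number of hyperplanes separating $x_n^c$ from both $x_n^a$ and $x_n^b$ is
\[\tfrac12\big(d(x^a_n,x^c_n)+d(x^c_n,x^b_n)-d(x^a_n,x^b_n)\big)=o(d_n).\]
Hence there are $o(d_n)$ exceptional hyperplanes. The corners are distinct in $\C$, so all four sets $W_{n,i}$ are non-empty for $\omega$--almost every $n$. Fix such an $n$. Hyperplanes from different sets $W_{n,i}$ cross, since each of the four intersections of their halfspaces contains some $x_n^a$.

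Choose $w_i\in W_{n,i}$. These four hyperplanes cross a $4$--cube, which lies in a standard flat $F_n$. We claim that every $w\in W_{n,1}$ crosses $F_n$. The carriers of $w_2,w_3,w_4$ intersect in a convex subcomplex which meets $F_n$ and is crossed by $w$. Each label in this subcomplex equals or commutes with each of the labels of $w_2,w_3,w_4$. As $\Delta$ has no triangles, it must be one of the four labels of $F_n$. So the subcomplex lies in $F_n$, which proves the claim. The same argument applies to each $W_{n,i}$.

Now let $w$ be a hyperplane separating some $x^a_n$ from $F_n$. If it separated all sixteen vertices from $F_n$, it would cross $w_1,\dots,w_4$, which is impossible in dimension $4$. It lies in no $W_{n,i}$, because it does not cross $F_n$. So $w$ is exceptional. Hence $d(x^a_n,F_n)=o(d_n)$, and all corners of the box lie in $F_\infty$. By median-convexity, so does the whole box.
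\end{proof}

\begin{proposition}[Topological characterisation]\label{prop:flats}
The limit flats are exactly the closed subsets of $\C$ homeomorphic to $\R^4$.
\end{proposition}

\begin{proof}
Let $\Phi$ be such a subset. By Theorem \ref{thm:bowditch}, it is a locally finite union of boxes. Those of dimension less than $4$ are nowhere dense in $\Phi$, so the $4$--boxes already cover $\Phi$. By Lemmas \ref{lem:boxes} and \ref{lem:intersect}, each of them lies in a unique limit flat. Let $\Phi_F$ be the union of those lying in $F_\infty$.

The sets $\Phi_F$ form a locally finite closed cover of $\Phi$. By Lemma \ref{lem:intersect}, the union $Z$ of their pairwise intersections is a closed set of dimension at most $2$. The complement of such a set in $\R^4$ is connected and dense \cite[Chapter IV]{HW41}. The sets $\Phi_F\setminus Z$ partition $\Phi\setminus Z$ into relatively open sets, so only one of them is non-empty. It follows that $\Phi\subseteq F_\infty$ for some $F$. Finally, $\Phi$ is closed in $F_\infty$, and it is open by invariance of domain. Hence $\Phi=F_\infty$.
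\end{proof}

\subsection{The flats through a point}

Let $\Omega_\s\subseteq\ns\Omega$ be the subgraph formed by the edges $F$ with $d(o,F)\in\Z_\s$. These are the edges whose limit flats contain $o$. Cycles in $\Omega_\s$ are understood to have standard finite length. Consider the equivalence relation on the short cycles of $\Omega_\s$ generated by sharing two edges which have no common endpoint. We call the union of the cycles in an equivalence class a \emph{page}. Pages depend only on the abstract graph $\Omega_\s$.

Let $\Gamma_\s\subseteq\ns\Gamma$ be the union of the strands over the squares $e\times f$ with $e\in E_{\lh,\s}$ and $f\in E_{\lv,\s}$.

\begin{proposition}[Pages]\label{prop:pages}
The graph $\Omega_\s$ has at least one page, and every page is isomorphic to $\Gamma_\s$.
\end{proposition}

\begin{proof}
Constant sequences embed $\Omega$ in $\Omega_\s$, so short cycles exist. Let $C$ be any short cycle of $\Omega_\s$. By Proposition \ref{prop:short}, applied coordinatewise, $C$ lies in $\Omega_S\cong\ns\Gamma$ for a unique element $S$ of the ultrapower of the set of sheets. Moreover, equivalent cycles give the same $S$. So the page of $C$ lies in the graph $\Omega'$ formed by the common edges of $\Omega_S$ and $\Omega_\s$.

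Choose edges $F,F'$ of $C$ which lie on the same strand and have no common endpoint. They meet $S$ at the same vertex $z$. By Lemma \ref{lem:cross}(3), we have $F\cap F'=\{z\}$. Lemma \ref{lem:gates}(3) then gives
\[d(o,z)\leq d(o,F)+d(o,F')\in\Z_\s.\]
Let $F''$ be any edge of $\Omega_S$, lying on the strand over $e\times f$. The map $p$ is $1$--Lipschitz, is an isometry on $S$, and collapses $F''$ to the centre of $e\times f$. So $d(z,F'')$ equals the distance in $\ns X$ from $p(z)$ to that centre. Consequently, $\Omega'$ is the union of the strands over those squares whose distance from $p(z)$ lies in $\Z_\s$.

The group $\pi_1K$ acts cocompactly on $X$ and preserves $M$. An element of its ultrapower moves $p(z)$ to within a bounded distance of the base vertex. It induces an isomorphism $\Omega'\cong\Gamma_\s$.

The short cycles of $\Gamma_\s$ correspond to choices of two elements of $E_{\lh,\s}$ and two elements of $E_{\lv,\s}$, and they cover $\Gamma_\s$. We can pass between any two choices by changing one element at a time, and consecutive cycles then share a whole strand. So all short cycles of $\Omega'$ are equivalent, and the page of $C$ is $\Omega'$.
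\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:recover}]
Item (1) is Proposition \ref{prop:hhg}. For (2), suppose that the cones of $\X$ at scales $\s$ and $\s'$ are homeomorphic. By homogeneity, we may choose a homeomorphism which preserves base points. By Proposition \ref{prop:flats} and Lemma \ref{lem:intersect}, it induces a bijection between the edges of $\Omega_\s$ and those of $\Omega_{\s'}$. Two edges have a common endpoint if and only if their images do.

These graphs have no cycles of length less than $5$. In such a graph, the vertices of valence at least $2$ correspond to the maximal sets of two or more edges which pairwise share an endpoint. The bijection therefore induces an isomorphism between the subgraphs spanned by the vertices of valence at least $2$. These subgraphs contain all cycles, so the isomorphism carries pages to pages. By Proposition \ref{prop:pages}, we obtain $\Gamma_\s\cong\Gamma_{\s'}$.

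This isomorphism preserves the vertices of valence greater than $2$. It either preserves or exchanges the two sides of the underlying complete bipartite graph. It also preserves the length $L+M(e,f)$ of each strand. Hence $M_\s$ is isomorphic to $M_{\s'}$ or to its transpose.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:recover} to the square complex of Theorem \ref{thm:arith}. If the two cones are homeomorphic, then $N_\s=(j_n-1)$ and $N_{\s'}=(j'_n-1)$ have the same residue modulo every $m$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:continuum}]
Fix $\omega$. For each of the $2^{\aleph_0}$ profinite integers $z$, choose a strictly increasing sequence of positive integers with $j_n\equiv z \pmod{n!}$. Then $\lim_\omega(j_n\bmod m)=z\bmod m$ for all $m$. By Theorem \ref{thm:main}, the cones at the scales $(\omega,(2^{2^{j_n}}))$ are pairwise non-homeomorphic. Each of them is also the cone for the scaling sequence $d_n=n$ and the image of $\omega$ under the injection $n\mapsto2^{2^{j_n}}$.
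\end{proof}

\end{document}
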